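\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PL{\mathrm{PL}}
\def\Flux{\mathrm{Flux}}
\def\Con{\mathrm{Con}}
\def\Lip{\mathrm{Lip}}
\def\dist{\mathrm{dist}}
\def\vol{\mathrm{vol}}
\def\id{\mathrm{id}}
\def\ab{\mathrm{ab}}
\def\pa{\partial}
\def\e{\varepsilon}

\begin{document}

\begin{center}
{\huge\bf Volume-preserving PL homeomorphisms and the flux}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\bf Abstract\end{center}
A theorem of Thurston says that, in dimension at least three, the volume-preserving diffeomorphisms with zero flux form a simple group. We prove the piecewise linear analogue for all connected manifolds of dimension $3$ or at least $6$. The main step holds in every dimension $n\geq3$: the volume constraint does not change the abelianization of the group of compactly supported PL homeomorphisms of an open ball. To show this we change the volume one simplex at a time and normalize the local contributions so that they are invariant under the elementary moves of triangulations.

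\tableofcontents

\section{Introduction and results}

Groups of volume-preserving transformations have an evident abelian quotient. An isotopy carries mass around the cycles of the manifold, and the homology class of this transport is its \emph{flux}. It is a basic question whether this accounts for all proper quotients.

For diffeomorphisms in dimension $n\geq 3$ the answer is due to Thurston \cite{Th}: the kernel of the flux in the identity component is simple (see \cite{Ba} for a proof). Fathi \cite{Fa} reached the same conclusion for homeomorphisms. In dimension two the statement fails in both categories \cite{Ba,CHS}.

Neither proof applies to piecewise linear (PL) maps. The smooth one rests on a small divisors theorem and the topological one on an infinite composition, and both constructions leave the PL category.

The PL case is delicate even without a volume. Epstein \cite{Ep} proved that the identity component has simple commutator subgroup, showed that it is perfect in dimension one, and asked about higher dimensions. Nariman \cite{Na} settled the case of surfaces, using the algebraic $K$-theory of $\R$; the general question is listed in \cite[Question 9.5]{NY}.

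In the presence of a volume, one has PL versions of Moser's theorem \cite{Ku,HP,BD} and results on subgroups in dimension two \cite{CR}. To our knowledge, the analogue of Thurston's theorem has not been established for any manifold of dimension at least three. Our main result is the following.

\medskip
\noindent{\bf Theorem.}\ \ {\it Let $M$ be a connected PL manifold without boundary, of dimension $n=3$ or $n\geq6$, with a PL volume $\mu$. Let $\PL_0(M,\mu)$ be the group of PL homeomorphisms that preserve $\mu$ and are joined to the identity by a compactly supported PL isotopy. Then the homomorphism
\[
\Flux:\PL_0(M,\mu)\longrightarrow H_1(M;\R)/\Gamma
\]
is surjective, and its kernel is a non-abelian simple group.}
\medskip

Here $\Gamma$ is the group of fluxes of closed isotopies. For example, the PL homeomorphisms of $\R^3$ with compact support and Jacobian $1$ form a simple group.

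\paragraph{Detailed description of results.}
In Section \ref{secflux} we define the flux and show that its kernel is generated by maps supported in balls of small volume (Prop.~\ref{frag}). This reduces the Theorem to the perfectness of the group $\PL_c(U,\mu)$ of compactly supported volume-preserving maps of an open ball $U$.

Sections \ref{secloc} and \ref{secext} contain the main argument. Its outcome (Thm.~\ref{compare}) is the isomorphism of abelianizations
\begin{equation}\label{iso}
\PL_c(U,\mu)^{\ab}\ \simeq\ \PL_c(U)^{\ab},\qquad n\geq3 .
\end{equation}
We attach to each volume a torsor over a divisible group containing the left side, and we lift to these torsors the operation of rescaling the volume of one simplex. The lifts may fail to commute, and may fail to respect the bisection of a simplex. Both defects can be removed, because the two ring homomorphisms
\[
\Z\big[(0,1]\big]\to\Z,\quad [a]\mapsto1,\qquad\qquad \Z\big[(0,1]\big]\to\R,\quad [a]\mapsto a
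\]
have comaximal kernels.

The Theorem is deduced in Section \ref{secsimple}. It requires the vanishing of the right side of \eqref{iso} for $n\neq4,5$. We know of no published proof of this auxiliary fact and give one in Appendix \ref{app}. The dimensions $4$ and $5$ are excluded only at that point, and we do not decide them.

\section{PL volumes and the flux}\label{secflux}

Throughout, $n\geq3$. Outside the Appendix all manifolds, homeomorphisms and embeddings are PL. A \emph{ball} is a closed PL $n$-ball, and a map is \emph{supported} in a set if it is the identity elsewhere. We write $\PL_c(M)$ for the group of compactly supported homeomorphisms, and $\PL_0(M)$ for those joined to the identity by a compactly supported isotopy.

We use two standard facts \cite{RS}. By the \emph{Alexander trick}, a homeomorphism supported in a ball is isotopic to the identity within that ball. By the \emph{disc theorem}, $\PL_0(M)$ is transitive on the balls in the interior of a connected $M$; if $M$ is oriented, it is transitive on the orientation-preserving embeddings of a finite disjoint union of balls in the interior.

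\begin{defn}
A measure on a simplex is \emph{uniform} if it is a positive multiple of Lebesgue measure. A \emph{PL volume} on $M$ is a sum of uniform measures on the $n$-simplices of some triangulation.
\end{defn}

\paragraph{Transfers.}
Let $p*\tau$ and $p'*\tau$ be adjacent $n$-simplices, and let $b$ be the barycentre of $\tau$. Their union is the join of $\pa\tau$ with the arc $[p,b]\cup[b,p']$. A PL volume on the arc gives one on the join: if $F$ is a facet of $\tau$ and $S$ is a segment of uniform mass $m$, give $F*S$ the uniform mass $m/n$. Every volume that is uniform on both simplices arises in this way.

Two volumes on the arc with the same mass differ by an increasing PL homeomorphism. Its join with the identity of $\pa\tau$ is called a \emph{transfer}. It is supported in the two simplices, and it changes their uniform masses $(a,a')$ to prescribed positive values $(a-m,a'+m)$.

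Transfers give the PL Moser theorem \cite{Ku,HP,BD}. In its proof, a \emph{staircase} is a polygonal path of real $1$-chains, each step of which changes one coefficient.

\begin{lem}\label{moser}
Let $P\subset M$ be a union of $n$-simplices of a triangulation, with connected interior. If $\nu-\mu$ has compact support in $P$ and total mass zero, then a product of transfers supported in $P$ carries $\mu$ to $\nu$.
\end{lem}
\begin{proof}
Subdivide so that both volumes are uniform on simplices. The dual graph of $P$ is connected, so $\nu-\mu=\pa c$ for a finite real $1$-chain $c$ in it. Choose a staircase from $0$ to $c$ so close to the straight segment that $\mu+\pa c'$ is positive at each of its points $c'$. Each step is realized by a transfer.
\end{proof}

\begin{cor}\label{emb}
Let $U$ be the interior of an oriented ball with a PL volume $\mu$. Every oriented ball of smaller volume embeds in $U$ preserving orientation and volume. Two such embeddings of a finite disjoint union of balls differ by an element of $\PL_c(U,\mu)$.
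\end{cor}
\begin{proof}
For existence, take an embedding whose image has the right volume and apply Lemma \ref{moser} to the image. For uniqueness, use the disc theorem and apply Lemma \ref{moser} to the closure of the complement.
\end{proof}

\paragraph{The flux.}
We follow the definition of mass flow in \cite{Fa}. A real simplicial $1$-cocycle $\alpha$ is locally the differential of a function that is affine on simplices, so it can be integrated along paths. For a compactly supported isotopy $h$ with $h_0=\id$ and $(h_1)_*\mu=\mu$, put
\begin{equation}\label{flux}
\langle\Flux(h),\alpha\rangle=\int_M\Big(\int_{t\mapsto h_t(x)}\alpha\Big)\,d\mu(x).
\end{equation}
This vanishes when $\alpha$ is exact on a compact polyhedron supporting $h$, so it defines a class in $H_1(M;\R)$. It is additive under concatenation. Dividing by the group $\Gamma$ of fluxes of isotopies with $h_1=\id$, we obtain the homomorphism in the Theorem.

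\begin{prop}\label{frag}
Let $M$ be connected and without boundary.

{\bf(1)} Every element of $H_1(M;\R)/\Gamma$ is the flux of a map that is the identity on a prescribed ball.

{\bf(2)} For every $\e>0$, the kernel of the flux is generated by the $\mu$-preserving maps supported in balls of volume less than $\e$.
\end{prop}
\begin{proof}
Suppose that an isotopy supported in a ball carries $\nu$ to $\nu'$, and that $\alpha=du$ on the ball. Then the integral \eqref{flux}, computed with $\nu$, equals $\int u\,d(\nu'-\nu)$. For a transfer of mass $m$ along a dual edge $e$ this is $m\int_e\alpha$. Hence a staircase from $0$ to a cycle $c$ gives a map with flux $[c]$. Every class has a representative $c$ missing a given ball, which proves (1). The same formula shows that the maps in (2) have zero flux.

Now let $f=h_1$ with $\Flux(h)=0$. We first cut up $h$ in the usual way \cite[Ch.~VI]{Hu}. Choose PL functions $\varphi_1,\dots,\varphi_s\geq0$, supported in balls of volume less than $\e$, whose sum is at most $1$ and equals $1$ on the support of $h$. Starting from $t_0=0$, add $\varphi_1/N,\dots,\varphi_s/N$ cyclically $N$ times, obtaining functions $t_0,\dots,t_r$.

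The maps $h_t$ are uniformly bi-Lipschitz and are Lipschitz in $t$, and $\Lip(t_i)=O(1/N)$ on the support of $h$. So for large $N$ the maps $g_i(x)=h_{t_i(x)}(x)$ are homeomorphisms, as are those obtained by interpolating between $t_{i-1}$ and $t_i$. Put $\mu_i=(g_i)_*\mu$. Then $f=f_r\cdots f_1$, where $f_i=g_ig_{i-1}^{-1}$ is supported in a ball $B_i$ with $\mu_{i-1}(B_i)<\e$.

Choose $K$ with $\mu_i<K\mu$ for all $i$. Triangulate $M$ so that the $B_i$ are subcomplexes, the $\mu_i$ are uniform on simplices, and vertex stars have $\mu$-volume less than $\e/K$. Write $\mu_i=\mu+\pa c_i$, where $c_0=0$ and $c_i-c_{i-1}$ lies in the dual graph of $B_i$. By the first paragraph, the cycle $c_r$ represents $\Flux(h)=0$. It is therefore a real combination of boundaries of dual $2$-cells.

Consider the groupoid whose objects are volumes and whose arrows are homeomorphisms carrying one volume to another. Divide it by the normal subgroupoid generated by automorphisms supported in balls of volume less than $\e$. Let $\mathcal O$ be the convex open set of chains $c$, in a large finite subgraph, with $0<\mu+\pa c<K\mu$. Each staircase in $\mathcal O$ defines an arrow of the quotient.

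Consecutive steps along one edge can be merged. The boundary of a coordinate rectangle gives the identity: either the two pairs of simplices have no common member and the transfers commute, or all three simplices lie in a vertex star. As $\mathcal O$ is convex and open, the arrow depends only on the ends of the staircase.

The map $f_i$ gives the same arrow as a staircase from $c_{i-1}$ to $c_i$ using only edges in $B_i$. So $f$ is the arrow from $0$ to $c_r$. We can also reach $c_r$ by adding multiples of the boundaries of dual $2$-cells one at a time. Each such stage is an automorphism of $\mu$ supported in a vertex star. Thus $f$ is trivial in the quotient, which is (2).
\end{proof}

\section{Changing the invariant volume}\label{secloc}

In this section and the next, $U$ is an open cube of volume $4$ containing the unit cube $C=[0,1]^n$, and
\[
A:=\PL_c(U,\vol)^{\ab}.
\]
Let $(B,\mu)$ be an oriented ball of volume less than $4$. Let $g$ be a $\mu$-preserving homeomorphism of $B$ fixing $\pa B$ pointwise. Embedding $B$ in $U$ and extending $g$ by the identity gives a class $[g]_\mu\in A$, which by Cor.~\ref{emb} does not depend on the embedding.

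This class is additive in $g$ and invariant under isomorphisms of $(B,\mu,g)$. It can be computed in any smaller ball that supports $g$. We need to know that it survives certain changes of $\mu$.

\begin{prop}\label{local}
Suppose that $g$ preserves two volumes $\mu,\nu$ on $B$, both of mass less than $4$. Suppose that $\mu=\nu$ outside a finite $g$-invariant complex in the interior of $B$, on which $g$ is simplicial and on whose $n$-simplices both volumes are uniform. Then $[g]_\mu=[g]_\nu$.
\end{prop}

The proof uses the following classical fact about compactly supported isotopy classes:
\begin{equation}\label{z2}
\PL_c(\R^n\setminus0)/\PL_0(\R^n\setminus0)\simeq\Z/2,\qquad n\geq3.
\end{equation}
Indeed, the simplicial group of compactly supported homeomorphisms of $\R^n$ fixing $0$ is contractible by the Alexander trick. Taking germs at $0$ therefore identifies the left side with $\pi_1(\PL_n)$, and $\pi_1(\PL_n)\simeq\pi_1(O_n)$ \cite[Essay V, \S5]{KS}.

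\begin{proof}
Comparing both volumes with their minimum, we may assume $\mu\leq\nu$. After a barycentric subdivision we may treat one orbit of $n$-simplices at a time. So let $\sigma,g\sigma,\dots,g^{k-1}\sigma$ be distinct, let $g^k=\id$ on $\sigma$, and let $\nu-\mu$ give mass $m$ to each of them.

The class of $g$ does not depend on how the added mass is spread over $\sigma$, provided it is copied to the other simplices by $g$. Indeed, a map given by Lemma \ref{moser} on $\sigma$, copied in the same way, commutes with $g$.

Fix a small simplex $O$ in the interior of $\sigma$, and let $O'$ be the union of its $k$ images. Given $N$, let $\mu_i$ be obtained from $\mu$ by adding mass $im/N$ to each simplex of the orbit, invariantly and outside $O'$. Let $\beta$ be the invariant measure with uniform mass $m/N$ on each component of $O'$.

By Cor.~\ref{emb}, the balls $(B,\mu_i)$ with $0\leq i<N$ embed in the interior of one ball $(B',\mu')$ of volume less than $4-km/N$, by embeddings that agree on $O'$. Let $g_i$ be the resulting copies of $g$. The function
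\[
\Delta(h)=[h]_{\mu'+\beta}-[h]_{\mu'}
\]
is additive on maps preserving both volumes, and $\Delta(g_i)=[g]_{\mu_{i+1}}-[g]_{\mu_i}$. Therefore
\begin{equation}\label{tele}
[g]_\nu-[g]_\mu=\Delta(g_0g_1\cdots g_{N-1}).
\end{equation}

Suppose first that $k=1$. Take $N=2$ and a point $x$ inside $O$. By the disc theorem, $g_0$ and $g_1$ are conjugate in $\PL_c(\mathring B'\setminus x)$. By \eqref{z2}, their product lies in $\PL_0(\mathring B'\setminus x)$. Since $H_1(\mathring B'\setminus x;\R)=0$, Prop.~\ref{frag} writes $g_0g_1$ as a product of $\mu'$-preserving maps supported in balls missing $x$. Without changing $\Delta(g_0g_1)$, we can concentrate $\beta$ so close to $x$ that it misses these balls. Then $\Delta$ vanishes on each factor, and \eqref{tele} is zero.

For general $k$ take $N=k$. The product in \eqref{tele} is then the identity on $O'$. The case already proved, applied to each component of $O'$ in turn, shows that \eqref{tele} is zero.
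\end{proof}

\section{Extension of characters}\label{secext}

Fix a divisible abelian group $D$ containing $A$. The purpose of this section is to prove the following.

\begin{thm}\label{extend}
The homomorphism $\PL_c(\mathring C,\vol)\to A$ extends to a homomorphism $\PL_c(\mathring C)\to D$.
\end{thm}

\subsection{The torsor of a filling}

A \emph{filling} is an oriented ball $B$ with a PL volume of mass at most $3$, together with an orientation-preserving identification of $\pa B$ with $\pa C$. Isomorphisms must respect both the volume and this identification. By coning and Lemma \ref{moser}, fillings of equal mass are isomorphic.

Choose a PL function $\varphi$ on $[0,1]^{n-1}$ that is positive inside, vanishes on the boundary and has integral $1$. Let $B+m$ be obtained by gluing the lens $\{(y,t):0\leq t\leq m\varphi(y)\}$ to the top face of $\pa B$. The top of the lens, parametrized by $y$, is the new top face. Stacking lenses by a vertical shear identifies $(B+m)+m'$ with $B+(m+m')$, and these identifications are associative.

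Fix a filling $B_0$ of mass $3$. For $B$ of mass $3$ define
\[
L(B)=\big(\mathrm{Iso}(B_0,B)\times D\big)\big/\big((hg,d)\sim(h,d+[g])\big),\qquad g\in\mathrm{Aut}(B_0).
\]
For $B$ of mass $r<3$ put $L(B)=L(B+(3-r))$. Each $L(B)$ is a $D$-torsor, and $L(B+m)=L(B)$. Isomorphisms of fillings induce maps of torsors, and an automorphism $g$ acts as translation by $[g]$.

\paragraph{Cells and rules.}
A \emph{cell} of $B$ is an orientation-preserving embedding $p$ of the standard $n$-simplex in the interior of $B$, under which the volume pulls back to a uniform measure of mass $a\leq1$. We identify embeddings that differ by an even permutation of the vertices. For $0<\lambda\leq1$, let $B_p^\lambda$ be the filling with the volume on $p$ multiplied by $\lambda$.

A \emph{rule} of type $(a,\lambda a)$ assigns to each filling with a cell of mass $a$ a map of torsors
\[
T_p^\lambda:L(B)\to L(B_p^\lambda),
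\]
compatibly with isomorphisms and with the identifications $L(B+m)=L(B)$.

Consider two fillings of mass $3$, each carrying one parametrized cell or two disjoint ones, with matching masses. By the disc theorem and Lemma \ref{moser}, there is an isomorphism between them matching the cells. This gives the following principle.
\begin{quote}
$(*)$ Two assignments of torsor maps to such configurations, with the same source and target and with the two compatibilities above, differ by an element of $D$ that is constant once the masses of the cells are fixed.
\end{quote}

A \emph{bisection} of a simplex cuts it in two along the hyperplane through an interior point of an edge and all the vertices not on that edge.

\begin{lem}\label{rules}
There are rules of all types satisfying
\begin{equation}\label{R1}
T_p^\lambda T_p^{\lambda'}=T_p^{\lambda\lambda'}.
\end{equation}
Moreover, there are $D$-valued functions $\kappa$ and $\delta$ such that
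\begin{align}
T_{p'}^{\lambda'}T_p^\lambda&=T_p^\lambda T_{p'}^{\lambda'}+\kappa(a,\lambda a;a',\lambda'a'),\label{R2}\\
T_p^\lambda&=T_{p_2}^\lambda T_{p_1}^\lambda+\delta_\lambda(a_1,a_2).\label{R3}
\end{align}
In \eqref{R2}, $p,p'$ are any cells of masses $a,a'$ with disjoint interiors. In \eqref{R3}, $p_1,p_2$ are the halves of any bisection of $p$, and $a_1,a_2$ are their masses.
\end{lem}
\begin{proof}
Choose a torsor map for one pair $(B,p)$ with $B$ of mass $3$. By Prop.~\ref{local}, an automorphism of the pair acts by the same translation on $L(B)$ and on $L(B_p^\lambda)$. So the choice spreads consistently to all pairs of mass $3$, and by adding lenses to all pairs. Thus the rules of each type form a $D$-torsor.

Choose a rule $E_a$ of each type $(1,a)$, and define the rule $T$ of type $(a,b)$ by $TE_a=E_b$. This gives \eqref{R1}.

For disjoint cells, \eqref{R2} follows from $(*)$. For cells that touch, we shrink them as follows. For each type $(a,b)$, fix a simplex $q$ in the interior of the standard one, of mass greater than $a-b$. By Lemma \ref{moser}, fix a homeomorphism $k$, equal to the identity on the boundary, that carries the volume with mass $a-b$ removed uniformly from $q$ to the uniform volume of mass $b$.

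Transplant $q$ and $k$ by parametrizations of $p$ and $p'$. By $(*)$, we have $T_p=kT_q$ and $T_{p'}=k'T_{q'}$ up to constants depending only on the types. The map $k$ commutes with $k'$. It fixes $q'$ pointwise, so it also commutes with $T_{q'}$. The same holds with the roles exchanged. Hence the commutator of $T_p,T_{p'}$ equals that of $T_q,T_{q'}$, whether or not $p$ and $p'$ touch. As $q$ and $q'$ are disjoint, \eqref{R2} follows.

Since $n+1\geq4$, the even permutations are transitive on oriented edges. We may therefore parametrize a bisected cell so that the edge being cut runs from the first vertex, lying in $p_1$, to the second. The point of division is determined by $a_1/a_2$. Now \eqref{R3} follows from $(*)$.
\end{proof}

\subsection{Removing the defects}

Let $\Lambda=\Z\big[(0,1]\big]$ be the ring with basis $[a]$ and product $[a][b]=[ab]$. Let $I$ be the ideal spanned by the differences $[a]-[b]$. Let $J$ be the ideal spanned by the elements
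\[
\rho(a,b)=[a]+[b]-[a+b],\qquad a+b\leq1.
\]
Then $\Lambda/J\simeq\R$, since an additive function on $(0,1]$ extends uniquely to $\R$. The two ideals are comaximal:
\[
1=i_0+j_0,\qquad i_0=2[1]-2[\tfrac12]\in I,\qquad j_0=\rho(\tfrac12,\tfrac12)\in J.
\]
Part (2) of the next lemma is a form of a classical result on the cocycle equation (cf.\ \cite{JKT}). Parts (1) and (3) are instances of the ``centre kills'' argument used for scissors congruences \cite{Du}.

\begin{lem}\label{alg}
{\bf(1)} The map $[a]-[b]\mapsto a-b$ induces an isomorphism $I/IJ\simeq\R$.

{\bf(2)} Let $\delta(a,b)\in D$ be symmetric, and suppose that
\[
\delta(a,b)+\delta(a+b,c)=\delta(b,c)+\delta(a,b+c)\qquad\text{for }a+b+c\leq1.
\]
Then there is a homomorphism $J\to D$ sending $\rho(a,b)$ to $\delta(a,b)$.

{\bf(3)} Let $\delta:I\times J\to D$ be biadditive, with $\delta(xz,y)=\delta(x,zy)$ for $z\in\Lambda$. Then there is an additive $w:\Lambda\to D$ with $w(xy)=\delta(x,y)$.
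\end{lem}
\begin{proof}
(1) By comaximality, $IJ=I\cap J$ and $I/(I\cap J)=\Lambda/J$.

(2) Set $\delta=0$ when an argument is zero. The formula
\[
(a,d)+(b,d')=(a+b,\,d+d'+\delta(a,b))
\]
defines a commutative, associative and cancellative partial addition on $[0,1]\times D$. Put $u=(\frac13,0)$. Consider formal sums $ku+x$ with $k\in\Z$ and $x\in[0,\frac13)\times D$, added by carrying $u$ when necessary. This addition is associative, because a sum of three such $x$ is always defined. We obtain an abelian extension of $\R$ by $D$, into which $[0,1]\times D$ maps additively. As $D$ is divisible, there is a retraction $r$ onto $D$. The homomorphism $[a]\mapsto r(a,0)$ has the required values on $J$.

(3) For $z\in I\cap J$ put $w(z)=\delta(z,j_0)+\delta(i_0,z)$. Then
\[
w(xy)=\delta(x,yj_0)+\delta(x,i_0y)=\delta(x,y).
\]
Extend $w$ to $\Lambda$ by divisibility.
\end{proof}

\begin{prop}\label{flat}
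There are maps $T_p^\lambda$, compatible with isomorphisms, that satisfy \eqref{R1}, \eqref{R2} and \eqref{R3} with $\kappa=0$ and $\delta=0$.
\end{prop}
\begin{proof}
Start with Lemma \ref{rules}. By \eqref{R1}, $\kappa$ defines an antisymmetric biadditive form on $I$, evaluated on $[a]-[\lambda a]$ and $[a']-[\lambda'a']$. Commuting both sides of \eqref{R3} past the rule of a disjoint cell shows that this form vanishes when one argument is $([1]-[\lambda])\rho(a_1,a_2)$. These elements span $IJ$. By Lemma \ref{alg}(1), $\kappa$ is an antisymmetric biadditive form $\kappa(m,m')$ on $\R$, where $m=a-\lambda a$ and $m'=a'-\lambda'a'$ are the masses removed.

Add to $T_p^\lambda$ the term $\kappa(e/2,m)$, where $e$ is the mass of $B$ outside $p$. Compatibility with lenses may be lost, but it is no longer needed. Relation \eqref{R1} is preserved. The defect in \eqref{R2} becomes
\[
\kappa(m,m')-\kappa(m/2,m')+\kappa(m'/2,m)=0.
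\]
With $m_i=a_i-\lambda a_i$, the defect in \eqref{R3} changes by
\[
\kappa\Big(\frac e2,m_1+m_2\Big)-\kappa\Big(\frac{e+a_2}2,m_1\Big)-\kappa\Big(\frac{e+\lambda a_1}2,m_2\Big).
\]
This does not depend on $e$, so \eqref{R3} holds with a new function $\delta_\lambda(a_1,a_2)$.

The maps now commute, so $\delta_\lambda$ is symmetric. Cutting one edge at two points, in either order, gives the identity in Lemma \ref{alg}(2). Thus $\delta_\lambda$ is a homomorphism $J\to D$. From \eqref{R1} we obtain
\[
\delta_{\lambda\lambda'}(y)=\delta_{\lambda'}(y)+\delta_\lambda([\lambda']y).
\]
This says that $\delta([1]-[\lambda],y):=\delta_\lambda(y)$ satisfies the hypothesis of Lemma \ref{alg}(3). Let $w$ be as there, and add $w([a]-[\lambda a])$ to $T_p^\lambda$. Relation \eqref{R1} and commutativity are preserved, and the defect in \eqref{R3} becomes
\[
\delta_\lambda(a_1,a_2)-w\big(([1]-[\lambda])\rho(a_1,a_2)\big)=0.\qedhere
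\]
\end{proof}

\subsection{Changing the triangulation}

We use the theorem of Ludwig and Reitzner \cite{LR}: \emph{any two dissections of a polyhedron in $\R^n$ into $n$-simplices with disjoint interiors are related by finitely many bisections and their inverses.}

\begin{proof}[Proof of Theorem \ref{extend}]
Let $\mathcal M$ be the set of PL volumes on $C$ that have mass at most $1$ and agree with $\vol$ near $\pa C$. For $\nu\leq\mu$ in $\mathcal M$, take a polyhedron in $\mathring C$ outside which they agree. Dissect it into simplices on which both are uniform, and put
\[
T(\mu,\nu)=\prod_\sigma T_\sigma^{\nu(\sigma)/\mu(\sigma)}:\ L(C,\mu)\to L(C,\nu),
\]
using the maps of Prop.~\ref{flat}. The order of the factors is immaterial. By \eqref{R3} and \cite{LR}, the product is unchanged when a simplex is dissected further. Hence it is independent of all choices. By \eqref{R1}, $T(\nu,\nu')T(\mu,\nu)=T(\mu,\nu')$.

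The set $\mathcal M$ is closed under minima, so these maps identify all the $L(C,\mu)$ with a single torsor $L$.

An element $f\in\PL_c(\mathring C)$ induces maps $L(C,\mu)\to L(C,f_*\mu)$. They intertwine $T(\mu,\nu)$ with $T(f_*\mu,f_*\nu)$, as one sees from a dissection on whose simplices $f$ is affine. Therefore $\PL_c(\mathring C)$ acts on $L$ by automorphisms of the torsor, that is, through a homomorphism to $D$. If $f$ preserves $\vol$, it acts on $L(C,\vol)$ by $[f]_{\vol}$.
\end{proof}

\section{Simplicity of the kernel}\label{secsimple}

Put $Q_n=\PL_c(\R^n)^{\ab}$. By the disc theorem, every orientation-preserving embedding of $\R^n$ in itself induces the identity on $Q_n$. So $Q_n$ is also the abelianization for the interior of any oriented ball, compatibly with inclusions.

\begin{prop}\label{Qn}
{\bf(1)} Every transfer has class zero in $Q_n$.

{\bf(2)} $Q_n$ is a quotient of the group of components of the space of smooth pseudo-isotopies of $S^{n-1}$. In particular, $Q_n=0$ for $n=3$ and for $n\geq6$.
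\end{prop}
The proof is in Appendix \ref{app}.

\begin{thm}\label{compare}
Let $n\geq3$, and let $(U,\mu)$ be the interior of a ball with a PL volume, or $\R^n$ with Lebesgue measure. Then inclusion induces an isomorphism $\PL_c(U,\mu)^{\ab}\simeq Q_n$.
\end{thm}
\begin{proof}
The case of $\R^n$ follows from the other by taking a union of cubes. By rescaling $\mu$ and using Lemma \ref{moser}, we may assume that $U$ is the cube of Section \ref{secloc}.

Any element of $\PL_c(U)$ becomes volume-preserving after composition with transfers. So $A\to Q_n$ is surjective, by Prop.~\ref{Qn}(1).

By Prop.~\ref{frag} and Cor.~\ref{emb}, every element of $A$ is the class of some $g\in\PL_c(\mathring C,\vol)$. If its image in $Q_n$ vanishes, then $g$ is a product of commutators in $\PL_c(\mathring C)$. Theorem \ref{extend} then gives $[g]_{\vol}=0$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Surjectivity is Prop.~\ref{frag}(1). Let $H$ be the kernel. By Theorem \ref{compare} and Prop.~\ref{Qn}, the group $\PL_c(\mathring B,\mu)$ is perfect for every ball $B\subset M$. It is nontrivial by Cor.~\ref{emb}, so $H$ is not abelian.

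Let $N$ be a normal subgroup of $H$ containing some $f\neq\id$. Choose a ball $B$ with $f(B)\cap B=\emptyset$. For $a,b\in\PL_c(\mathring B,\mu)$, the usual double commutator identity (cf.\ \cite{Ep}) gives $[a,b]=[[a,f],b]\in N$. Hence $N$ contains $\PL_c(\mathring B,\mu)$.

Let $g\in H$ be supported in a ball $B'$ with $\mu(B')<\mu(B)$. The disc theorem carries $B'$ onto a ball of the same volume in $\mathring B$. Applying Lemma \ref{moser} inside and outside that ball, we obtain $k\in\PL_0(M,\mu)$ with $k(B')\subset\mathring B$. By Prop.~\ref{frag}(1), we can cancel the flux of $k$ without changing it on $B'$. Then $k\in H$ and $kgk^{-1}\in N$, so $g\in N$. Such maps $g$ generate $H$ by Prop.~\ref{frag}(2), and therefore $N=H$.
\end{proof}

\section{Conclusion and outlook}

The proof of simplicity works in any dimension $n\geq3$ in which $Q_n=0$. Conversely, if $Q_n\neq0$, then Theorem \ref{compare} shows that simplicity fails for $\R^n$. In dimensions $4$ and $5$ the analogue of Thurston's theorem is thus equivalent to the vanishing of $Q_n$, which we have not determined. The upper bound in Prop.~\ref{Qn} is unlikely to vanish there, since an exotic diffeomorphism of $S^4$ is announced in \cite{GGH}.

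The hypothesis $n\geq3$ enters the proof of \eqref{iso} three times: through \eqref{z2}, through the vanishing of $H_1$ of a punctured ball, and through the symmetry of a bisection.

It would be interesting to compare the higher homology of the two groups in \eqref{iso}. The symplectic case in dimension at least four needs another idea, because a piecewise constant symplectic form cannot be rescaled on one simplex alone.

\appendix
\section{Proof of Prop.~\ref{Qn}}\label{app}

We write $[f]$ for the class of $f$ in $Q=Q_n$. We first show that it is stable under small Lipschitz perturbations. We then smooth $f$ skeleton by skeleton, following the scheme of Munkres \cite{Mu}, and keep track of the class. Two results from differential topology are used.
\begin{itemize}
\item[(a)] For $k\leq6$, every diffeomorphism of $S^{k-1}$ extends over the disc \cite{Sm,Ce1,KM}.
\item[(b)] The space of pseudo-isotopies of $S^{k-1}$ is connected for $k=3$ \cite{Ha} and for $k\geq6$ \cite{Ce2}.
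\end{itemize}

\begin{lem}\label{lines}
If $f\in\PL_c(\R^n)$ preserves every line parallel to a fixed direction, then $[f]=0$.
\end{lem}
\begin{proof}
Use coordinates $(y,t)$, with $t$ along the lines. Let $h,h'\geq0$ be compactly supported PL functions of $y$. An \emph{arrow} $\alpha:h\to h'$ is a PL homeomorphism $(y,t)\mapsto(y,\alpha_y(t))$ with $\alpha_y(t)=t$ for $t\leq0$ and $\alpha_y(t)=t-h+h'$ for $t\geq h$. For $\beta:k\to k'$, the \emph{stack} $\alpha\oplus\beta:h+k\to h'+k'$ is $\alpha_y(t)$ for $t\leq h$ and $h'+\beta_y(t-h)$ for $t\geq h$.

For arrows with the same ends put $d(\alpha,\beta)=[\beta^{-1}\alpha]$. Conjugation by vertical shears acts trivially on $Q$, so $d$ is additive under stacking. Hence
\[
e(\alpha,\beta)=d(\alpha\oplus\beta,\,\beta\oplus\alpha)
\]
is additive in each argument.

Let $s(h,c):h\to ch$ be the arrow of constant slope $c$. Its $m$-fold stack is $s(mh,c)$, which is also its conjugate by $t\mapsto mt$. For two such arrows, therefore, $m^2e=e$. Taking $m=2,3$ gives $e=0$. So stacks of constant-slope arrows can be reordered without changing their class.

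After a translation, $f$ is an arrow $h\to h$. Take the affine functions whose graphs contain the non-vertical $(n-1)$-faces of a triangulation for $f$. Truncate them to $[0,h]$ and sort their values pointwise, obtaining $0=a_0\leq\dots\leq a_N=h$. The slope $\pa_tf$ does not jump across vertical faces, so it is constant on each component of $\{a_i<t<a_{i+1}\}$. Hence $f$ is a stack of arrows $s(h_i,c_i)$.

Expand the $h_i$ in the hat functions $e_v$ of a common triangulation, and reorder so as to collect the terms belonging to each vertex $v$. Each block is an arrow from $h(v)e_v$ to itself. It has the form $t\mapsto e_v\,w(t/e_v)$ with $w\in\PL_c(\R)$. This formula defines a homomorphism on $\PL_c(\R)$, which is a perfect group \cite{Ep}. So every block has class zero.
\end{proof}

A transfer is conjugate to a map of a convex bipyramid that preserves the lines parallel to its axis. This proves part (1).

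\paragraph{Lipschitz limits.}
If $\Lip(f-\id)<1$, then the maps $F_i=(f_1,\dots,f_i,x_{i+1},\dots,x_n)$ are homeomorphisms, and $F_iF_{i-1}^{-1}$ changes only one coordinate. So $[f]=0$ by Lemma \ref{lines}.

Let $\mathcal L$ be the set of compactly supported bi-Lipschitz homeomorphisms $f$ such that $\Lip(f-f_i)\to0$ for some $f_i\in\PL_c(\R^n)$. By what we have just seen, $[f_i]$ is eventually constant. This defines a class $[f]$, which is locally constant on $\mathcal L$ for the Lipschitz seminorm.

Let $K$ be a finite complex in $\R^n$ of dimension less than $n$. Let $\Con(K)$ be the set of compactly supported bi-Lipschitz homeomorphisms $f$ that are smooth off $K$ and have the following property. For each simplex $\tau$ of $K$ there are $\e>0$ and a positively homogeneous map $f_\tau$ with
\begin{equation}\label{con}
f(p+v)=f(p)+f_\tau(v),\qquad p\in\mathring\tau,\quad|v|\leq\e\,\dist(p,\pa\tau).
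\end{equation}
For a vertex, the distance is read as $1$. It follows that $f_\tau(v+v')=f_\tau(v)+f_\tau(v')$ when $v'$ is parallel to $\tau$. So $f_\tau$ induces a homogeneous \emph{normal map} $\bar f_\tau$ from the quotient by the direction of $\tau$ to the quotient by the direction of $f(\tau)$. Condition \eqref{con} persists when $K$ is subdivided.

\begin{lem}\label{add}
We have $\Con(K)\subset\mathcal L$. If $f,u\in\Con(K)$ and $u$ fixes $K$ pointwise, then $fu\in\Con(K)$ and $[fu]=[f]+[u]$.
\end{lem}
\begin{proof}
Call a function \emph{approximable} if it is locally a Lipschitz limit of PL functions. Smooth functions and continuous piecewise polynomials are approximable, by interpolation on fine subdivisions of bounded shape. PL partitions of unity then turn local approximations into global ones. A homogeneous function that is approximable off the origin is approximable: approximate it on the boundary of a cube and take the cone. Downward induction on $\dim\tau$ in \eqref{con} now gives $f\in\mathcal L$. The same induction, using homogeneity, gives
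\begin{equation}\label{second}
|D^2f(x)|\leq c/\dist(x,K).
\end{equation}

The map $fu$ satisfies \eqref{con} with $(fu)_\tau=f_\tau u_\tau$. Choose PL maps $u_i\to u$. We may assume that they fix $K$. Indeed, $(u_i-\id)|_K$ is PL with small Lipschitz constant, and we subtract a compactly supported extension with the same properties, given by McShane's formula for a polyhedral norm and truncation.

Then $|u_i(x)-u(x)|\leq\delta_i\,\dist(u(x),K)$ with $\delta_i\to0$. By \eqref{second}, $fu_i\to fu$ in the Lipschitz seminorm. For fixed $i$, approximating $f$ gives $[fu_i]=[f]+[u_i]$. The claim follows.
\end{proof}

Let $\mathcal E_k$ be the group of elements of $\Con(\{0\})$ on $\R^k$ that fix $0$. In logarithmic polar coordinates, an element is the identity for $s\gg0$ and has the form $(\theta,s)\mapsto(\gamma(\theta),s+\ell(\theta))$ for $s\ll0$. A slowly cut off radial isotopy removes $\ell$ and leaves a pseudo-isotopy of $S^{k-1}$. Smooth paths of pseudo-isotopies, taken to be products near the ends, give Lipschitz-continuous paths in $\mathcal E_k$ with uniformly bounded supports. By (b), $\mathcal E_k$ is path connected for $k=3$ and for $k\geq6$.

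It therefore suffices to prove that $Q$ equals the subgroup $Q^{(-1)}$ of classes of elements of $\mathcal E_n$.

For $0\leq j<n$, let $Q^{(j)}$ be generated by the classes of elements of $\Con(X^j)$, where $X^j$ is the $j$-skeleton of any finite simplicially collapsible complex $X\subset\R^n$. Every triangulation of a cube has a collapsible subdivision, by Whitehead's theorem \cite[Ch.~II]{Hu}. Hence $Q^{(n-1)}=Q$. We shall prove that $Q^{(j)}\subset Q^{(j-1)}$.

\paragraph{Spindles.}
Let $\sigma$ be an $l$-simplex with barycentric coordinates $t_i$. Fix a smooth function $\psi$ on $(0,\infty)$ with $\psi(1)=1$, with $\psi'<0$ on $(0,2)$, and with $\psi=0$ on $[2,\infty)$. Define $r$ on $\mathring\sigma$ by
\[
\sum_i\psi(t_i/r)=1,
\]
and set $r=0$ elsewhere on the affine hull of $\sigma$. The function $r$ is Lipschitz, is smooth on $\mathring\sigma$, and satisfies $\frac12\min t_i\leq r\leq\min t_i$ there. Near a proper face, in a region as in \eqref{con}, it is a homogeneous function of the coordinates that vanish on that face.

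Use coordinates $x$ along $\sigma$ and $y\in\R^{n-l}$ normal to it. For $w\in\mathcal E_{n-l}$ and small $\eta>0$, put
\[
w_{[\sigma]}(x,y)=\Big(x,\ \eta r(x)\,w\Big(\frac y{\eta r(x)}\Big)\Big),
\]
and let $w_{[\sigma]}$ be the identity where $r=0$. This map belongs to $\Con(\sigma)$, fixes $\sigma$, and varies continuously along the paths in $\mathcal E_{n-l}$ described above. Suppose $\sigma$ lies in a complex, and $\tau$ is a simplex of dimension at most $l$ that is not a face of $\sigma$. For small $\eta$, the map $w_{[\sigma]}$ is the identity on a region around $\tau$ as in \eqref{con}.

\begin{lem}\label{spindle}
The class of $w_{[\sigma]}$ lies in $Q^{(l-1)}$. It is zero if $n-l\geq6$.
\end{lem}
\begin{proof}
The second claim follows from the connectedness of $\mathcal E_{n-l}$. The first is clear for $l=0$.

For $l\geq1$, bisect $\sigma$ into $\sigma_1$ and $\sigma_2$, obtaining a collapsible complex $Y$. The three spindles are conjugate by orientation-preserving affine maps. By Lemma \ref{add}, the product $w_{[\sigma]}^{-1}w_{[\sigma_1]}w_{[\sigma_2]}$ has the same class as $w_{[\sigma]}$. Since $w$ is homogeneous near $0$, this product is the identity near $\mathring\sigma_1$ and $\mathring\sigma_2$. It therefore belongs to $\Con(Y^{l-1})$.
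\end{proof}

\paragraph{Smoothing along one simplex.}
Let $f\in\Con(X^j)$, put $k=n-j$, and let $\sigma$ be a $j$-simplex. The normal map $\bar f_\sigma$ induces a diffeomorphism $\gamma_\sigma$ between $(k-1)$-spheres of rays. Call $\sigma$ \emph{removable} if $\gamma_\sigma$ extends to a diffeomorphism of discs.

In that case there is a diffeomorphism $h$ that equals $\bar f_\sigma$ outside a compact set and is linear near $0$. Put $w=\bar f_\sigma^{-1}h\in\mathcal E_k$. The normal map of $fw_{[\sigma]}$ along $\sigma$ is linear, so
\[
(fw_{[\sigma]})_\sigma(x,y)=S(x+\vartheta(y),\,y),
\]
where $S$ is linear and $\vartheta$ is homogeneous and smooth off $0$. Take a cutoff function $\chi$ equal to $1$ near $0$, and put
\[
u_s(x,y)=\big(x-s\,\vartheta(y)\,\chi(y/\eta r(x)),\ y\big),\qquad0\leq s\leq1,
\]
again extended by the identity. For small $\eta$ the perturbation is a contraction in $x$. So $u_s$ is a path in $\Con(X^j)$ fixing $X^j$, and $[u_1]=0$.

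The map $fw_{[\sigma]}u_1$ is smooth along $\mathring\sigma$ and agrees with $f$ near the other open $j$-simplices. By Lemmas \ref{add} and \ref{spindle}, its class is $[f]$ modulo $Q^{(j-1)}$.

\paragraph{The induction.}
Follow a sequence of elementary collapses of $X$ to a vertex. We smooth $f$ along each $j$-simplex $\sigma$ at the moment when it is deleted. By (a), it only remains to make $\sigma$ removable when $k\geq7$. There are two cases.

\emph{Case 1: $\sigma$ is the free face of a $(j+1)$-simplex $\tau$.} Let $g$ be a compactly supported diffeomorphism of $\R^{k-1}$ that is the identity near $0$. The spindle $g_{[\tau]}$ is smooth off $\pa\tau$. It lies in $\Con(X^j)$, fixes $X^j$, and has class zero by Lemma \ref{spindle}. Its normal map along $\sigma$ acts on the sphere of rays as a copy of $g$ in one hemisphere. Every orientation-preserving isotopy class of $S^{k-1}$ has such a representative. So for suitable $g$, the simplex $\sigma$ is removable for $fg_{[\tau]}$. No face of $\tau$ has been deleted yet, so the simplices already smoothed are unaffected.

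\emph{Case 2: $\sigma$ is deleted with a free $(j-1)$-face $\omega$.} All other $j$-simplices containing $\omega$ have been smoothed. So $\bar f_\omega$ induces a homeomorphism of $S^k$ that is a diffeomorphism away from the point given by $\sigma$. In suitable affine charts at this point and its image, it has the form $y\mapsto\bar f_\sigma(y)/(1+\vartheta(y))$, with $\vartheta$ a homogeneous function. It maps the complement of a small round disc diffeomorphically onto the complement of a smooth star-shaped disc. Under radial identifications, the boundary map is $\gamma_\sigma$. Hence $\sigma$ is already removable.

For $j\geq1$ we end with an element of $\Con(X^{j-1})$. For $j=0$ we end with a map that is smooth off one vertex $v$. A translation carries $v$ to $0$. Composing on the left with a compactly supported smooth isotopy, which is a translation near the moving image of this point, joins the map within $\mathcal L$ to an element of $\mathcal E_n$. In both cases $[f]\in Q^{(j-1)}$.

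Therefore $Q=Q^{(-1)}$, which proves part (2).\hfill$\blacksquare$

\begin{thebibliography}{99}

\bibitem{Ba} A.~Banyaga. {\em The structure of classical diffeomorphism groups}. Kluwer, Dordrecht, 1997.

\bibitem{BD} M.~Bertelson and J.~Distexhe. PL approximations of symplectic manifolds. arXiv:2112.10118.

\bibitem{CR} D.~Calegari and D.~Rolfsen. Groups of PL homeomorphisms of cubes. arXiv:1401.0570.

\bibitem{Ce1} J.~Cerf. {\em Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}. Lecture Notes in Math.~53, Springer, 1968.

\bibitem{Ce2} J.~Cerf. La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie. {\em Publ. Math. IH\'ES}, 39:5--173, 1970.

\bibitem{CHS} D.~Cristofaro-Gardiner, V.~Humili\`ere, and S.~Seyfaddini. Proof of the simplicity conjecture. {\em Ann. of Math.}, 199:181--257, 2024.

\bibitem{Du} J.~L. Dupont. {\em Scissors congruences, group homology and characteristic classes}. World Scientific, 2001.

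\bibitem{Ep} D.~B.~A. Epstein. The simplicity of certain groups of homeomorphisms. {\em Compositio Math.}, 22:165--173, 1970.

\bibitem{Fa} A.~Fathi. Structure of the group of homeomorphisms preserving a good measure on a compact manifold. {\em Ann. Sci. \'Ecole Norm. Sup.}, 13:45--93, 1980.

\bibitem{GGH} D.~Gabai, D.~Gay, and D.~Hartman. Pseudo-isotopy and diffeomorphisms of the 4-sphere I: loops of spheres. arXiv:2505.12088.

\bibitem{Ha} A.~Hatcher. A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$. {\em Ann. of Math.}, 117:553--607, 1983.

\bibitem{HP} A.~Henriques and I.~Pak. Volume-preserving PL-maps between polyhedra. Preprint, 2004.

\bibitem{Hu} J.~F.~P. Hudson. {\em Piecewise linear topology}. Benjamin, New York, 1969.

\bibitem{JKT} B.~Jessen, J.~Karpf, and A.~Thorup. Some functional equations in groups and rings. {\em Math. Scand.}, 22:257--265, 1968.

\bibitem{KM} M.~Kervaire and J.~Milnor. Groups of homotopy spheres I. {\em Ann. of Math.}, 77:504--537, 1963.

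\bibitem{KS} R.~Kirby and L.~Siebenmann. {\em Foundational essays on topological manifolds, smoothings, and triangulations}. Ann. of Math. Studies 88, Princeton, 1977.

\bibitem{Ku} G.~Kuperberg. A volume-preserving counterexample to the Seifert conjecture. {\em Comment. Math. Helv.}, 71:70--97, 1996.

\bibitem{LR} M.~Ludwig and M.~Reitzner. Elementary moves on triangulations. {\em Discrete Comput. Geom.}, 35:527--536, 2006.

\bibitem{Mu} J.~Munkres. Obstructions to the smoothing of piecewise-differentiable homeomorphisms. {\em Ann. of Math.}, 72:521--554, 1960.

\bibitem{Na} S.~Nariman. PL homeomorphisms of surfaces and codimension $2$ PL foliations. arXiv:2207.04936.

\bibitem{NY} S.~Nariman and M.~Yazdi. Problem list on foliations and diffeomorphism groups. arXiv:2503.18274.

\bibitem{RS} C.~Rourke and B.~Sanderson. {\em Introduction to piecewise-linear topology}. Springer, 1972.

\bibitem{Sm} S.~Smale. Diffeomorphisms of the $2$-sphere. {\em Proc. Amer. Math. Soc.}, 10:621--626, 1959; On the structure of manifolds. {\em Amer. J. Math.}, 84:387--399, 1962.

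\bibitem{Th} W.~Thurston. On the structure of the group of volume preserving diffeomorphisms. Unpublished manuscript.

\end{thebibliography}

\end{document}
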